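\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\renewcommand{\P}{{\bf P}}
\newcommand{\C}{{\bf C}}
\newcommand{\R}{{\bf R}}
\newcommand{\Ex}{\mathbb{E}}
\renewcommand{\O}{\mathcal{O}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Pic}{Pic}

\title{Subvarieties of Hurwitz spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Hurwitz space of simply branched covers of $\P^1$ of degree $d\geq 3$ with $b$ ordered branch points has dimension $b-3$. We prove that all of its subvarieties of dimension at least $800\,d^2\sqrt b$ are of general type. The same holds, with a constant depending only on the group, for Galois covers with any non-abelian simple group and arbitrary ramification.
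\end{abstract}

\maketitle

\section{Introduction}

Let $H^{\rm ord}_{d,g}$ be the moduli space of simply branched covers of $\P^1$ of degree $d$ and genus $g$, with an ordering of the $b=2g+2d-2$ branch points. This is the space that Harris and Mumford compactified by admissible covers \cite{HM}. More generally, given a finite group $G$ and a sequence $c=(c_1,\dots,c_b)$ of non-trivial conjugacy classes, we have the space $H_{G,c}$ of connected $G$-covers of $\P^1$ with ordered branch points $x_1,\dots,x_b$ and monodromy in $c_i$ around $x_i$. It is a finite \'etale cover of $M_{0,b}$. Taking $G=S_d$ and the class of transpositions recovers $H^{\rm ord}_{d,g}$.

The birational type of Hurwitz spaces is a central problem about them. It is the motivation that Deopurkar and Patel give for their syzygy divisors \cite{DP}. For applications, one needs the birational type of the subvarieties as well. A family of covers written down in terms of free parameters is a unirational subvariety of a Hurwitz space, and finding such subvarieties is a standard method in inverse Galois theory \cite{FV,Ko}. The Bombieri--Lang conjecture predicts that rational points can accumulate only on subvarieties that are not of general type. How large can these subvarieties be?

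The published work on spaces with ordered branch points concerns the space as a whole. Farkas and Mullane proved that the stack of admissible covers has big canonical class, and obtained the same for the coarse space in the trigonal case \cite{FM}. Alexeev, Donagi, Farkas, Izadi, and Ortega proved a result of this kind for $W(E_6)$-covers with $24$ branch points \cite{ADFIO}. These proofs express the canonical class through particular effective divisors, which give no information on the subvarieties that they contain. For other moduli spaces, there are theorems for subvarieties of small codimension, such as Weissauer's for codimension at most $g-13$ in $A_g$ \cite{We}. There are also theorems for all subvarieties after adding a level structure that grows with the dimension, such as Brunebarbe's \cite{Br}.

We show that for a fixed group, the subvarieties that are not of general type have a vanishingly small fraction of the dimension of the Hurwitz space.

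\begin{theorem}[Main]\label{thm:main}
Let $G$ be a non-abelian finite group. There is a constant $C_G$ with the following property. If each of the classes $c_1,\dots,c_b$ generates $G$, then every irreducible closed subvariety of $H_{G,c}$ of dimension at least $C_G\sqrt b$ is of general type.

For $d\geq3$, every irreducible closed subvariety of $H^{\rm ord}_{d,g}$ of dimension at least $800\,d^2\sqrt b$ is of general type.
\end{theorem}

Here \emph{general type} refers to a smooth projective model, and the subvariety is not assumed to be generic in any sense. The hypothesis on the classes holds for all ramification types when $G$ is simple, and for all odd classes in $S_d$. For $g$ large compared to $d$, the theorem applies to $H^{\rm ord}_{d,g}$ itself, to the components of its Maroni and syzygy divisors, and to every locus defined by splitting types whose dimension meets the bound.

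\begin{corollary}\label{cor:main}
Let $G$ and $c$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item Let $K$ be the function field of a rationally connected variety, for example $\C(t_1,\dots,t_m)$. A geometrically connected $G$-cover of $\P^1_K$ of type $c$ with $K$-rational branch points has fewer than $C_G\sqrt b$ moduli.
\item Assume the Bombieri--Lang conjecture. For every number field $k$ over which $H_{G,c}$ is defined, the Zariski closure of $H_{G,c}(k)$ has dimension less than $C_G\sqrt b$.
\end{enumerate}
\end{corollary}

The theorem fails if we drop either the ordering of the branch points or the hypothesis on the classes (see \S\ref{sec:examples}). In particular, it does not determine the Kodaira dimension of the unordered spaces studied in \cite{DP}. We do not know whether $\sqrt b$ can be replaced by a constant, and we do not prove that the small subvarieties that are not of general type lie in a proper closed subset.

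The proof constructs divisors directly on the subvariety $Y$. Any $\dim Y+3$ branch points that move independently on $Y$ have a Jacobian, which is a twisted canonical form. It vanishes where three of these points collide, and where two of them collide tangentially. If two branch points collide transversally and nothing else degenerates, their monodromies commute. The Hodge index theorem on the cover shows that commuting collisions cannot dominate. A randomly chosen Jacobian therefore has enough zeros to pay for the twist.

The use of the Hodge index theorem on ramification curves comes from Kulikov's work on Chisini's conjecture \cite{Ku}, and has a precursor in Nori's work on nodal curves \cite{No}. Our random choice is the greedy basis of a matroid in a random order. We analyze it with the Margulis--Russo formula and a resampling argument, both standard in discrete probability.

In \S\ref{sec:collisions}, we define the Jacobians and a model of $\P^1$ over $Y$ adapted to them. In \S\ref{sec:jac}, we estimate their orders of vanishing. In \S\ref{sec:hodge}, we prove the inequality coming from the monodromy. The two estimates are combined in \S\ref{sec:computation}.

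The ground field is $\C$, and the target $\P^1$ is unparametrized. Divisor classes have real coefficients. A sum over $i\neq j$ runs over ordered pairs, and $a_+$ denotes $\max(a,0)$.

\section{Collisions of branch points}\label{sec:collisions}

In this section, we attach weights to the branch points and record how these points come together in codimension one.

\subsection{The setup}\label{sec:setup}
We may assume that $G$ has trivial center. Indeed, if $G/Z(G)$ were abelian, it would be generated by the image of $c_1$, which would be a single element. Then $G$ would be abelian. So $G/Z(G)$ and the images of the $c_i$ again satisfy the hypotheses of Theorem~\ref{thm:main}. The induced map of Hurwitz spaces is finite, and a finite cover of a variety of general type is of general type. We repeat this until the center is trivial.

For $G$ with trivial center, the Hurwitz space carries a universal cover \cite{FV}. Let $Y$ be a smooth projective model of a subvariety of $H_{G,c}$ of dimension $n\geq1$. Set
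\[ K=\C(Y), \qquad N=n+3\leq b.\]
We get a geometrically connected $G$-cover of $\P^1_K$, with distinct branch points $x_1,\dots,x_b$ that we may take to lie in $K$. Their cross-ratios generate a subfield of transcendence degree $n$.

\subsection{The Jacobians}
Consider the vectors
\[ v_i=(dx_i,\,1,\,x_i,\,x_i^2)\in \Omega_{K/\C}\oplus K^3 .\]
They span this $N$-dimensional space. To see this, note that a linear form vanishing on all $v_i$ consists of a derivation $\partial$ and a polynomial $a$ of degree at most two with $\partial x_i+a(x_i)=0$. Such a $\partial$ kills all cross-ratios. Hence $\partial=0$, and then $a=0$.

Call $S\subset\{1,\dots,b\}$ a \emph{basis} if the $v_i$ for $i\in S$ form a basis. The \emph{Jacobian} of $S$ is
\[ \omega_S=\bigwedge_{i\in S}v_i\in\Omega^n_{K/\C}\setminus\{0\}.\]

\begin{proposition}\label{prop:transform}
A change of coordinate $\gamma\in\PGL_2(K)$ preserves the linear dependence of subsets of the $v_i$, and multiplies $\omega_S$ by $\prod_{i\in S}\gamma'(x_i)$.
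\end{proposition}
\begin{proof}
We have $d(\gamma(x_i))=\gamma'(x_i)(dx_i+\theta(x_i))$, where $\theta$ is a polynomial of degree at most two with coefficients in $\Omega_{K/\C}$. We also have
\[(1,\gamma(x),\gamma(x)^2)=\gamma'(x)\cdot A(1,x,x^2),\]
where $A=\operatorname{Sym}^2\gamma/\det\gamma$ has determinant $1$. Thus $v_i$ changes to $\gamma'(x_i)\Phi(v_i)$, for a linear map $\Phi$ of determinant $1$ that is independent of $i$.
\end{proof}

\subsection{The weights}
For a set of indices $R$, let $V_R$ be the $K$-span of the $v_j$ with $j\in R$. Choose $t_1,\dots,t_b$ independently and uniformly in $[0,1]$. Say that $j$ is \emph{known before} $i$ if $v_j$ lies in the span of the $v_l$ with $t_l<t_i$. From now on, $S$ is the random set
\[ S=\{\,i : i \text{ is not known before } i\,\}.\]
It is almost surely a basis.

A \emph{$t$-random subset} of a set contains each element independently with probability $t$. Let $q_i(t)$ be the probability that $v_i\notin V_R$, for a $t$-random subset $R$ of the indices other than $i$. Define the \emph{weight} of $i$ by
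\[ p_i=\Pr(i\in S)=\int_0^1q_i(t)\,dt.\]
Then $0<p_i\leq1$ and $\sum p_i=N$. For a set of indices $J$, put
\[ p(J)=\sum_{i\in J}p_i, \qquad w(J)=\sum_{i\neq j\in J}p_ip_j\leq p(J)^2.\]

\subsection{A centered model}
Let $E\subset Y$ be a prime divisor with uniformizer $\varpi\in K$. Call a coordinate on $\P^1_K$ \emph{centered at $E$} if every set of branch points with a common reduction modulo $\varpi$ has weight at most $N/2$.

Centered coordinates exist. Suppose that the set $J$ of branch points with a certain reduction has $p(J)>N/2$. Arrange that all $x_i$ are regular along $E$, pick $j\in J$, and replace $x$ by $(x-x_j)/\varpi$. The points outside $J$ now reduce to $\infty$, and their weight is less than $N/2$. The points of $J$ stay finite, and the orders of their differences drop by one. Any remaining set of excessive weight lies in $J$ and has at least two elements, so the process stops.

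Let $Y^\circ\subset Y$ be a dense open set over which the $x_i$ are disjoint sections and the cover is \'etale away from them. The original coordinate is centered at each divisor meeting $Y^\circ$. Choose a centered coordinate at each of the finitely many other prime divisors. These choices extend $\P^1\times Y^\circ$ to a $\P^1$-bundle $P\to U$ with sections $x_i$, where $Y\setminus U$ has codimension at least two. We freely remove further subsets of codimension two, and identify $\Pic U$ with $\Pic Y$. In particular, we take the components of $U\setminus Y^\circ$ to be smooth and disjoint.

Let $m_E(i,j)$ be the order of contact of the sections $x_i$ and $x_j$ over $E$. We may assume that it is the same at all points of $E\cap U$. Set
\[ h_i=\tfrac12\,c_1(x_i^*T_{P/U}).\]
The section $x_i$ has class $\frac12c_1(T_{P/U})+h_i$. Restricting this class to $x_j$ gives
\begin{equation}\label{eq:pair}
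\sum_E m_E(i,j)\,E=h_i+h_j \qquad (i\neq j).
\end{equation}
By Proposition~\ref{prop:transform}, $\omega_S$ is a rational section of $K_Y+2\sum_{i\in S}h_i$. Let $o_E=\Ex(\ord_E\omega_S)$ be its expected order along $E$. Averaging over $S$, we get
\begin{equation}\label{eq:K}
K_Y+2\sum_i p_ih_i=\sum_E o_E\,E.
\end{equation}

\subsection{Clusters}
A \emph{cluster of level $r\geq 1$ over $E$} is an equivalence class, with at least two elements, of the relation $m_E(i,j)\geq r$. The same set occurring at several levels counts as several clusters. Thus exactly $m_E(i,j)$ clusters over $E$ contain both $i$ and $j$. Every cluster $J$ has $p(J)\leq N/2$.

The clusters index the blow-ups that separate the sections. We treat them in order of increasing level. When we reach $J$, the sections indexed by $J$ pass through a common center of codimension two, which lies in the smooth locus of the preimage of $E$. We blow up this center. Call the final result $\widetilde P\to U$. Let $s_i\subset\widetilde P$ be the strict transform of $x_i$, and let $F_J$ be the total transform of the exceptional divisor of $J$.

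The $s_i$ are disjoint. Together with the preimage of $U\setminus Y^\circ$, they form a divisor with simple normal crossings. After pushing forward to $U$, we have
\begin{equation}\label{eq:numbers}
s_i^2=2h_i-\sum_E\#\{J \text{ over } E: i\in J\}\,E,\qquad F_J^2=-E,\qquad F_J\cdot F_{J'}=0,
\end{equation}
where $J$ is a cluster over $E$ and $J'$ is any other cluster. Also, $s_i\cdot F_J$ equals $E$ if $i\in J$, and $0$ otherwise.

\begin{definition}
Just before blowing up the center of $J$, take a small ball around a general point of this center, and remove the sections and the preimage of $E$. We call $J$ \emph{abelian} if the cover has abelian monodromy over the resulting open set. We call $J$ \emph{special} if it is non-abelian and has the form $\{i,j\}$ with $m_E(i,j)=1$.
\end{definition}

\section{The zeros of the Jacobians}\label{sec:jac}

In this section, we bound $o_E$ from below in terms of the weights of the clusters. The cover plays no role here.

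\subsection{The local estimate}
For a cluster $J$ and $k=1,2$, let $A_k(J)$ be the number of $i\in S\cap J$ such that at least $k$ elements of $J$ are known before $i$.

\begin{proposition}\label{prop:local}
For every $E$, the order $\ord_E\omega_S$ is at least each of
\[ \sum_J A_1(J)-1,\qquad \sum_J A_2(J),\qquad \frac12\sum_{\substack{J=\{i,j\}\\ m_E(i,j)\geq2}}A_1(J),\]
where $J$ runs over the clusters over $E$. In particular, $o_E\geq0$.
\end{proposition}
\begin{proof}
Take a local coordinate on $P$ in which all $x_i$ are regular along $E$, and write $m=m_E$. The $v_i$ lie in the lattice $M=\Omega_{\O_{Y,E}/\C}\oplus\O_{Y,E}^3$, and $\ord_E\omega_S$ is the order of $\omega_S$ in $\wedge^NM$. For $i\in S$, let $z_i\geq0$ be the largest integer such that $v_i\in\varpi^{z_i}M$ modulo the $K$-span of the vectors known before $i$. Then $\ord_E\omega_S\geq\sum z_i$.

For $i\neq j$, we have
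\begin{equation}\label{eq:log}
\frac{v_i-v_j}{x_i-x_j}\in m(i,j)\cdot\Big(\frac{d\varpi}{\varpi},0,0,0\Big)+M.
\end{equation}
Suppose $i\in S$ and $j$ is known before $i$. Then \eqref{eq:log} gives
\begin{equation}\label{eq:z1} z_i\geq m(i,j)-1.\end{equation}
Suppose in addition that two distinct indices $l,l'$ with $m(l,l')\geq1$ are known before $i$. Subtracting a multiple of the vector \eqref{eq:log} for $l,l'$ removes the logarithmic term, and we get
\begin{equation}\label{eq:z2} z_i\geq m(i,j).\end{equation}

For $i\in S$, let $m_i$ be the maximum of $m(i,j)$ over the $j$ known before $i$, or $0$ if there are none. Then $\sum_JA_1(J)=\sum m_i$. Apply \eqref{eq:z1} to the earliest $i$ with $m_i>0$, and \eqref{eq:z2} to all later ones. This gives the first bound.

If $i$ is counted by $A_2(J)$ for $r\geq 1$ clusters $J$, then one of them has level at least $r$. So \eqref{eq:z2} gives $z_i\geq r$, which proves the second bound.

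Finally, all two-element clusters containing $i$ have the same second element $j$, and there are at most $m(i,j)$ of them. If $m(i,j)\geq2$ and $j$ is known before $i$, then \eqref{eq:z1} gives $z_i\geq m(i,j)/2$. This proves the third bound.
\end{proof}

\subsection{Dependence among the branch points}
On an arbitrary subvariety, the $v_i$ need not be in general position. We measure their dependence as follows. For $i\neq j$, let $R$ be a $t$-random subset of the indices other than $i$ and $j$, and set
\[ \rho_{ij}(t)=\Pr\big(v_i\notin V_R,\ v_i\in V_{R\cup j}\big),\qquad \rho_{ij}=\int_0^1t\,\rho_{ij}(t)\,dt.\]
The exchange property of linear dependence gives $\rho_{ij}(t)=\rho_{ji}(t)$. Differentiating $q_i$ with respect to the inclusion probability of each index in turn gives the Margulis--Russo formula $-q_i'(t)=\sum_{j\neq i}\rho_{ij}(t)$. Integrating by parts, we get
\begin{equation}\label{eq:rho}
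\sum_{j\neq i}\rho_{ij}=p_i-q_i(1)\leq p_i.
\end{equation}
For a cluster $J$, put
\[ \rho(J)=\sum_{i\neq j\in J}\rho_{ij},\qquad Z_k(J)=\Ex A_k(J)+\rho(J).\]

\begin{lemma}\label{lem:prob}
Let $J$ be a cluster with $s$ elements, and let $Q(t)=\sum_{i\in J}q_i(t)$.
\begin{enumerate}
\item For $k\in\{1,2\}$ with $k<s$, we have
\[ Z_k(J)\geq\frac1{20}\int_0^1t^{k-1}\min(st,10)\,Q(t)\,dt.\]
\item Suppose $s\geq3$, and choose $j(i)\in J\setminus i$ for each $i\in J$. Then
\[ Z_2(J)\geq\sum_{i\in J}\int_0^1t\,\big(q_i(t)-q_{j(i)}(t)\big)_+\,dt.\]
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $i\in J$ and condition on $t_i=t$. The set $R=\{l:t_l<t\}$ is a $t$-random subset of the indices other than $i$.

(1) The index $i$ is counted by $A_k(J)$ whenever $v_i\notin V_R$ and $|R\cap J|\geq k$. Let $\beta_k$ be the probability of the second event. Obtain $R'$ from $R$ by independently resampling the elements of $J\setminus i$. The events $v_i\notin V_{R'}$ and $|R\cap J|\geq k$ are independent. Hence
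\[ \Pr\big(v_i\notin V_R,\ |R\cap J|\geq k\big)\geq q_i(t)\beta_k-\Pr\big(v_i\notin V_{R'},\ v_i\in V_R\big).\]
Pass from $R'$ to $R$ one index at a time. Every intermediate set is $t$-random, so $v_i$ enters the span at the step for $j$ with probability $t(1-t)\rho_{ij}(t)$. The subtracted term is therefore at most $\sum_{j\in J\setminus i}t\rho_{ij}(t)$.

A fixed set of at least $s/4$ indices other than $i$ meets $R$ with probability at least
\[ 1-e^{-st/4}\geq \tfrac12\min(st/4,1)\geq\tfrac1{20}\min(st,10).\]
It also does so with probability at least $t$. The set $J\setminus i$ contains one such set, and two disjoint ones if $s\geq3$. Thus $\beta_k\geq t^{k-1}\min(st,10)/20$. Integrate over $t$ and sum over $i$.

(2) Write $j=j(i)$ and pick $l\in J\setminus\{i,j\}$. The index $i$ is counted by $A_2(J)$ whenever $l\in R$, $v_i\notin V_R$, and $v_j\in V_R$. We have
\begin{align*}
\Pr(v_i\notin V_R\mid l\in R)&=q_i(t)-(1-t)\rho_{il}(t),\\
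\Pr(v_j\notin V_R\mid l\in R)&\leq\Pr(v_j\notin V_{R\setminus j})=q_j(t)+t\rho_{ij}(t).
\end{align*}
So $i$ is counted with probability at least $t(q_i(t)-q_j(t))_+-t\rho_{il}(t)-t\rho_{ij}(t)$. Again, integrate and sum.
\end{proof}

\subsection{Heavy and light clusters}
Call a cluster \emph{heavy} if $p(J)>10$, and \emph{light} otherwise. Fix $\tau\in(0,1]$, and set
\[ a_i=\int_0^\tau q_i(t)\,dt\leq\min(p_i,\tau).\]

\begin{proposition}\label{prop:weights}
Let $J$ be a cluster.
\begin{enumerate}
\item If $J$ is heavy, then $p(J)\leq\frac54\,\Ex A_2(J)$.
\item If $J$ is light, then $p(J)^2\leq40\,Z_1(J)$.
\item If $J$ is light and $|J|\geq3$, then
\[ p(J)^2\leq\frac{84}{\tau}Z_2(J)+6\sum_{i\neq j\in J}a_ia_j.\]
\end{enumerate}
\end{proposition}
\begin{proof}
Since $A_2(J)\geq|S\cap J|-2$, we have $\Ex A_2(J)\geq p(J)-2$. This gives (1).

For the other two parts, we use the identity
\begin{equation}\label{eq:square}
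\Big(\int_0^1\phi\Big)^2=2\int_0^1\phi(t)\Big(\int_0^t\phi\Big)dt.
\end{equation}
For a light cluster, $\int_0^tQ\leq\min(st,10)$ in the notation of Lemma~\ref{lem:prob}. Taking $\phi=Q$ and using Lemma~\ref{lem:prob}(1) gives (2).

For (3), write $p(J)=\sum_{i\in J}a_i+\int_\tau^1Q$. Take $\phi$ to be $Q$ on $[\tau,1]$ and zero elsewhere. We get
\[ \Big(\int_\tau^1Q\Big)^2\leq\frac2\tau\int_0^1t\min(st,10)\,Q(t)\,dt\leq\frac{40}\tau Z_2(J).\]
Next, for $j=j(i)$ we have
\[ a_i^2\leq(a_i-a_j)_+^2+2a_ia_j\leq2\int_0^1t\,(q_i-q_j)_+\,dt+2a_ia_j,\]
by \eqref{eq:square} with $\phi=(q_i-q_j)_+\leq1$. Lemma~\ref{lem:prob}(2) now yields
\[ \Big(\sum_{i\in J}a_i\Big)^2\leq2Z_2(J)+3\sum_{i\neq j\in J}a_ia_j.\]
We conclude using $(x+y)^2\leq2x^2+2y^2$.
\end{proof}

\section{An inequality from the monodromy}\label{sec:hodge}

In this section, we bound the abelian clusters in terms of the non-abelian ones.

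\subsection{Vectors attached to group elements}
Let $\Sigma\subset G$ be the union of the classes $c_i$.

\begin{lemma}\label{lem:kernel}
There are a constant $\epsilon\in(0,1]$ depending only on $G$, and a map $f$ from $\Sigma$ to a Euclidean space, such that:
\begin{enumerate}
\item $f$ sums to zero on each class, and $|f|$ is constant and at most $1$ on each class;
\item $f(\sigma)\cdot f(\sigma')\geq\epsilon$ whenever $\sigma$ and $\sigma'$ commute;
\item for every proper subgroup $\Gamma\subset G$, every convex combination of the $f(\sigma)$ with $\sigma\in\Sigma\cap\Gamma$ has length at least $\epsilon$.
\end{enumerate}
If $\Sigma$ is the class of transpositions in $S_d$, we can take $\epsilon=1/(2d(d-1))$.
\end{lemma}
\begin{proof}
Make each class into a graph by joining the elements that do not commute. Conjugation by a vertex $\sigma$ preserves the component of $\sigma$ and fixes the other components pointwise. As the class generates $G$, all of $G$ preserves each component. So the graph is connected.

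Let $\Lambda$ be the direct sum of the Laplacians of these graphs, acting on $\R^\Sigma$. Let $\Pi$ be the orthogonal projection onto the functions that sum to zero on each class. By connectedness, $\Lambda\geq2\lambda\Pi$ for some $\lambda>0$. Let $B$ be the matrix with entry $1$ for non-commuting elements of different classes, and $0$ elsewhere. For small $\eta>0$, the matrix
\[ \Theta=\Lambda-\lambda\Pi-\eta\,\Pi B\Pi\]
is positive semi-definite, and its kernel consists of the class functions. Choose $f$ whose Gram matrix is a positive multiple of $\Theta$, scaled so that $|f|\leq 1$. Since $\Theta$ is invariant under conjugation, (1) holds.

The diagonal entries of $\Theta$ are positive, since each class has at least two elements. The entry for two distinct commuting elements of a class $c_i$ is $\lambda/|c_i|$. The entry for commuting elements of distinct classes $c_i$ and $c_j$ is $\eta$ times the proportion of non-commuting pairs in $c_i\times c_j$. This is positive because both classes generate the non-abelian group $G$. So (2) holds for small $\epsilon$.

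A proper subgroup contains none of the classes. Hence a probability vector supported on it is not a class function, and (3) follows by compactness. There are finitely many possible $\Sigma$, so $\epsilon$ can be chosen to depend only on $G$.

For transpositions, the graph is the line graph of the complete graph on $d$ vertices. Its smallest non-zero Laplace eigenvalue is $d$. Take the Gram matrix
\[ \frac1{2d}\Big(\Lambda-\frac d2\,\Pi\Big)\geq\frac14\,\Pi.\]
Its diagonal entries lie in $[1/6,1]$, and its entry for disjoint transpositions is $1/(4|\Sigma|)=1/(2d(d-1))$. A probability vector $\mu$ with a zero coordinate has $|\Pi\mu|\geq1/|\Sigma|$, which gives (3).
\end{proof}

\subsection{The Hodge index theorem over $Y$}
We use the theorem of Boucksom, Demailly, P\u{a}un, and Peternell \cite[Theorem~2.2]{BDPP}: a divisor class on a smooth projective variety is pseudo-effective if it has non-negative degree on the general member of every covering family of curves.

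\begin{lemma}\label{lem:hodge}
Let $\pi\colon X\to U$ be a projective morphism from a normal variety, whose general fiber is a smooth connected curve. Let $D$ be an $\R$-Cartier divisor on $X$ of degree zero on the general fiber. Then $-\pi_*(D^2)$ is pseudo-effective on $Y$.
\end{lemma}
\begin{proof}
Pull $D$ back to a resolution of $X$, and extend it to a smooth projective compactification $X'$ that maps to $Y$. By flattening, there is a birational morphism $Y'\to Y$, with $Y'$ smooth and projective, such that the main component $X''$ of $X'\times_YY'$ is flat over $Y'$. Let $D''$ be the pull-back of our divisor to $X''$, and let $\theta$ be the push-forward of $-(D'')^2$ to $Y'$.

Let $T$ be the normalization of a general member of a covering family of curves on $Y'$. Then $X''\times_{Y'}T$ is an integral surface, and $D''$ has degree zero on its fibers over $T$. The Hodge index theorem gives $\theta\cdot T\geq0$. So $\theta$ is pseudo-effective. Its push-forward to $Y$ is $-\pi_*(D^2)$.
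\end{proof}

\subsection{The inequality}
Fix a numerical class of curves $\alpha$ on $Y$ that has non-negative degree on all pseudo-effective divisors. For a quantity $y_E$ depending on $E$, write
\[ \langle y\rangle=\sum_E y_E\,(E\cdot\alpha).\]
Inside the brackets, a sum over $J$ runs over the clusters over $E$. Note that $E\cdot\alpha\geq0$ for all $E$.

Suppose $E$ carries a special cluster. Let $\mathcal N_E$ be the set of non-abelian clusters of level one over $E$, so that $1\leq|\mathcal N_E|\leq b/2$. Let $I_E$ be the set of indices that belong to none of them. We say that $E$ has \emph{type I} if $p(I_E)\geq N/2$, and \emph{type II} otherwise. Put
\[\iota=\sum_{E\text{ of type I}}E\cdot\alpha.\]

\begin{proposition}\label{prop:hodge}
We have
\[ \epsilon\,\Big\langle\sum_{J\text{ abelian}}w(J)\Big\rangle+\frac{\epsilon^2N^2}{2b}\,\iota\ \leq\ \Big\langle\sum_{J\text{ non-abelian}}\ \sum_{i\in J}p_i^2\Big\rangle+2\sum_ip_i\,|h_i\cdot\alpha|.\]
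\end{proposition}
\begin{proof}
Let $\varphi\colon X\to\widetilde P$ be the normalization of $\widetilde P$ in the function field of the cover, and let $\pi\colon X\to U$ be the projection. If $F$ is a divisor on $\widetilde P$ and $u$ is a locally constant vector-valued function on $\varphi^{-1}(F)$, then $u\,\varphi^*F$ is a vector-valued Cartier divisor. We build $D$ from three kinds of such divisors. We multiply them using the Euclidean inner product.

\smallskip\noindent\emph{The sections.}
The branch divisor of $\varphi$ has normal crossings, so its local fundamental groups are abelian. The monodromy of a small loop around $s_i$ therefore defines a locally constant function $\sigma_i\colon\varphi^{-1}(s_i)\to c_i$. Put
\[ D_1=\sum_ip_i\,f(\sigma_i)\,\varphi^*s_i.\]
On a general fiber of $\pi$, the function $\sigma_i$ takes all values in $c_i$ equally often. So $D_1$ has degree zero there.

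\smallskip\noindent\emph{The abelian clusters.}
Let $J$ be abelian. Consider the preimage in $X$ of a small ball around a point of the center of $J$. Each of its connected components has abelian stabilizer in $G$. On such a component, the functions $\sigma_i$ for $i\in J$ are therefore constant, and their values commute. In this way, they define commuting locally constant functions on $\varphi^{-1}(F_J)$. Put
\[ u_J=\sum_{i\in J}p_if(\sigma_i),\qquad D_2=\sum_{J\text{ abelian}}u_J\,\varphi^*F_J.\]
Let $\kappa_i\leq1$ be the value of $|f|^2$ on $c_i$. By Lemma~\ref{lem:kernel}(2),
\begin{equation}\label{eq:uJ}
|u_J|^2\geq\sum_{i\in J}\kappa_ip_i^2+\epsilon\,w(J).
\end{equation}

\smallskip\noindent\emph{The divisors of type I.}
Let $E$ have type I, and let $F^0\subset\widetilde P$ be the strict transform of $P|_E$. The monodromy around $F^0$ is a locally constant function $z$ on $\varphi^{-1}(F^0)$, and its values are conjugate to each other. They are non-trivial. Otherwise, near the center of a special cluster, the cover of $P$ would be branched only along two transverse smooth divisors, and the cluster would be abelian.

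Let $F_E$ be the pull-back of $E$ to $\widetilde P$ minus $\sum_{J\in\mathcal N_E}F_J$. Its support is the union of $F^0$ and the $F_J$ for the abelian clusters $J$ of level one. For these $J$, the argument above shows that $z$ extends to a locally constant function on $\varphi^{-1}(F_J)$ that commutes with $\sigma_i$ for $i\in J$. If $i$ lies in no cluster over $E$, then $s_i$ crosses $F^0$ transversally, and $\sigma_i$ commutes with $z$ above the crossing.

Thus, on each connected component $W$ of $\varphi^{-1}(F_E)$, the function $z$ is constant, and all values of the $\sigma_i$ with $i\in I_E$ lie in its centralizer. This centralizer is a proper subgroup, because $G$ has trivial center. Define $u_E$ on $W$ to be $\sum_{i\in I_E}p_i\bar f_i$, where $\bar f_i$ is the average of $f(\sigma_i)$ over the points of $W\cap\varphi^{-1}(s_i)$ above a general point of $E$. By Lemma~\ref{lem:kernel}(3), we have $|u_E|\geq\epsilon N/2$. Hence
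\begin{equation}\label{eq:uE}
\frac{|u_E|^2}{|\mathcal N_E|}\geq\frac{\epsilon^2N^2}{2b}.
\end{equation}
Put
\[ D_3=\sum_{E\text{ of type I}}\frac{u_E}{|\mathcal N_E|}\,\varphi^*F_E.\]

\smallskip\noindent\emph{The self-intersection.}
Let $D=D_1+D_2+D_3$. After pushing forward to $U$, we have $F_E^2=-|\mathcal N_E|\,E$. The product $s_i\cdot F_E$ is $E$ for $i\in I_E$ and $0$ otherwise.

Any two of the divisors $F_J$ and $F_E$ used in $D_2+D_3$ have product zero by \eqref{eq:numbers}, and their supports are disjoint or nested. In the nested case, $G$ permutes transitively the connected components above the smaller support, so each of these components contributes zero to the product. Distinct summands of $D_2+D_3$ are therefore orthogonal.

Write a bar for the average over connected components. By the same transitivity, the summand for $J$ contributes $2\overline{|u_J|^2}E$ to $\pi_*(D^2)/|G|$ through its product with $D_1$, and $-\overline{|u_J|^2}E$ through its square. The summands of $D_3$ behave in the same way. Using \eqref{eq:numbers} for $D_1^2$, we obtain
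\begin{multline*}
\frac{\pi_*(D^2)}{|G|}=2\sum_i\kappa_ip_i^2h_i
+\sum_E\Big(\sum_{J\text{ abelian}}\overline{|u_J|^2}-\sum_J\sum_{i\in J}\kappa_ip_i^2\Big)E\\
+\sum_{E\text{ of type I}}\frac{\overline{|u_E|^2}}{|\mathcal N_E|}\,E.
\end{multline*}
By Lemma~\ref{lem:hodge}, applied to each coordinate of $D$, this class has non-positive degree on $\alpha$. The proposition follows from \eqref{eq:uJ}, \eqref{eq:uE}, and $\kappa_i,p_i\leq1$.
\end{proof}

\section{The canonical class of a subvariety}\label{sec:computation}

We now combine the two estimates.

\subsection{The computation}

\begin{theorem}\label{thm:big}
Let $\epsilon$ be as in Lemma~\ref{lem:kernel}. If $\epsilon N\geq400\sqrt b$, then $K_Y$ is big.
\end{theorem}
\begin{proof}
Since $N\leq b$, the hypothesis gives $\sqrt b\geq400$. Suppose that $K_Y$ is not big. Then there is a non-zero class $\alpha$, non-negative on all pseudo-effective divisors, with $K_Y\cdot\alpha\leq0$. In this proof, we write $h_i$ for the number $h_i\cdot\alpha$.

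\smallskip\noindent\emph{Normalization.}
The cross-ratios of the $x_i$ have zeros and poles only along divisors that carry a cluster. They generate a field of transcendence degree $n$, so the sum of these divisors is big, and has positive degree on $\alpha$. By \eqref{eq:pair}, not all $h_i$ vanish. Scale $\alpha$ so that
\[\sum_ip_i|h_i|=1.\]
By \eqref{eq:pair}, we have $h_i+h_j\geq0$ for $i\neq j$. So at most one $h_i$ is negative. If there is one, it has the smallest absolute value, which is at most $1/N$. Hence
\[ 1-\frac2N\leq\sum_ip_ih_i\leq1.\]

For symmetric coefficients $y_{ij}$, equation \eqref{eq:pair} gives
\begin{equation}\label{eq:sum}
\Big\langle\sum_J\sum_{i\neq j\in J}y_{ij}\Big\rangle=2\sum_ih_i\sum_{j\neq i}y_{ij}.
\end{equation}
Put $\rho_E=\sum_J\rho(J)$, summed over the clusters over $E$. From \eqref{eq:K}, \eqref{eq:rho}, and \eqref{eq:sum}, we get
\begin{equation}\label{eq:budget}
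\langle o\rangle\leq2,\qquad\langle\rho\rangle\leq2,\qquad\Big\langle\sum_J\sum_{i\neq j\in J}a_ia_j\Big\rangle\leq2\tau b.
\end{equation}
Likewise,
\begin{equation}\label{eq:total}
\Big\langle\sum_Jw(J)\Big\rangle=2\sum_ip_ih_i(N-p_i)\geq2N-6.
\end{equation}

\smallskip\noindent\emph{Heavy clusters.}
By Propositions~\ref{prop:local} and~\ref{prop:weights}(1),
\begin{equation}\label{eq:heavy}
\Big\langle\sum_{J\text{ heavy}}p(J)\Big\rangle\leq\frac54\langle o\rangle\leq\frac52.
\end{equation}
Since the model is centered, $w(J)\leq\frac N2\,p(J)$. So the heavy clusters contribute at most $5N/4$ to \eqref{eq:total}, and
\begin{equation}\label{eq:light}
\Big\langle\sum_{J\text{ light}}w(J)\Big\rangle\geq\frac{3N}4-6.
\end{equation}

\smallskip\noindent\emph{Light non-abelian clusters.}
We claim that
\begin{equation}\label{eq:L}
L:=\Big\langle\sum_{J\text{ light, non-abelian}}p(J)^2\Big\rangle\leq128\sqrt b+560+40\,\iota.
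\end{equation}
We split these clusters into three groups, and apply one of the three bounds of Proposition~\ref{prop:local} to each.

First, take the clusters with at least three elements, and set $\tau=6/\sqrt b$. By Proposition~\ref{prop:weights}(3) and \eqref{eq:budget}, they contribute at most
\[ \frac{84}\tau\langle o+\rho\rangle+12\tau b\leq56\sqrt b+72\sqrt b=128\sqrt b.\]

Second, take the clusters $\{i,j\}$ with $m_E(i,j)\geq2$. By Proposition~\ref{prop:weights}(2), they contribute at most $40\langle2o+\rho\rangle\leq240$.

The remaining clusters are special. For every $E$, Propositions~\ref{prop:local} and~\ref{prop:weights}(2) give
\begin{equation}\label{eq:special}
\sum_{J\text{ light}}p(J)^2\leq40\,(o_E+\rho_E+1).
\end{equation}
If $E$ has type II, then $o_E+\rho_E\geq1$. Indeed, if $\mathcal N_E$ contains a heavy cluster, then $o_E\geq8$. Otherwise, the clusters in $\mathcal N_E$ are light and have total weight at least $N/2$, so
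\[ \sum_{J\in\mathcal N_E}p(J)^2\geq\frac{(N/2)^2}{b/2}\geq80,\]
and we apply \eqref{eq:special}. Thus the divisors of type II have total degree at most $\langle o+\rho\rangle\leq4$ on $\alpha$. Summing \eqref{eq:special} over the divisors of both types, we see that the special clusters contribute at most $40(4+4+\iota)$. This proves \eqref{eq:L}.

\smallskip\noindent\emph{Abelian clusters.}
We have $\sum_{i\in J}p_i^2\leq\min(p(J),p(J)^2)$. So Proposition~\ref{prop:hodge} and \eqref{eq:heavy} yield
\[ \epsilon\,\Big\langle\sum_{J\text{ abelian}}w(J)\Big\rangle\leq L+\frac92-\frac{\epsilon^2N^2}{2b}\,\iota\leq L+\frac92-80\,\iota.\]
The light non-abelian clusters contribute at most $L$ to \eqref{eq:light}. As $\epsilon\leq1$, we conclude that
\[ 300\sqrt b-6\ \leq\ \epsilon\Big(\frac{3N}4-6\Big)\ \leq\ 2L+\frac92-80\,\iota\ \leq\ 256\sqrt b+1125.\]
This contradicts $\sqrt b\geq400$.
\end{proof}

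Theorem~\ref{thm:main} follows from Theorem~\ref{thm:big} and the reduction in \S\ref{sec:setup}, with $C_G=400/\epsilon$. For simple covers, $S_d$ has trivial center, and Lemma~\ref{lem:kernel} gives $400/\epsilon=800\,d(d-1)$.

\begin{proof}[Proof of Corollary~\ref{cor:main}]
In (1), the cover defines a rational map from a rationally connected variety to $H_{G,c}$. The closure of its image is rationally connected, so it is a point or is not of general type. In (2), each irreducible component of the closure has a dense set of $k$-points. The Bombieri--Lang conjecture says that a positive-dimensional variety with this property is not of general type.
\end{proof}

\subsection{The hypotheses}\label{sec:examples}
We end with two examples showing that the assumptions in Theorem~\ref{thm:main} are needed.

\begin{example}
Smooth curves of bidegree $(d,k)$ on $\P^1\times\P^1$, with $d,k\geq3$, have genus $g=(d-1)(k-1)$. They give a unirational subvariety of dimension $(d+1)(k+1)-7>g$ in the Hurwitz space of degree $d$ covers with \emph{unordered} branch points. So no bound that is sublinear in $b$ holds for that space. By Theorem~\ref{thm:main}, for $k$ large compared to $d$, ordering the branch points turns this subvariety into one of general type.
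\end{example}

\begin{example}
For abelian $G$, the space $H_{G,c}$ is $M_{0,b}$ whenever it is non-empty. For a non-abelian example, consider the curves
\[ y^3=\prod_{i=1}^{b-2}\frac{u-u_i}{u+u_i},\]
viewed as $S_3$-covers of the line with coordinate $x=u^2$. The monodromy is a transposition at $0$ and $\infty$, and a $3$-cycle at each $u_i^2$. The free parameters $u_i$ show that the corresponding Hurwitz space has a unirational component of dimension $b-3$ for every $b\geq4$. Here the class of $3$-cycles does not generate the group.
\end{example}

\end{document}
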